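# The local rate of isotonic least squares in $[0,1]^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $d\ge2$, we fit a coordinatewise nondecreasing function by least squares to $n$ noisy observations at independent uniform points of $[0,1]^d$. At an interior point near which the regression function is smooth with positive partial derivatives, we prove that the mean squared error is $O(n^{-2/(d+2)})$. Earlier bounds for this estimator were global and of order $n^{-1/d}$, up to logarithms. For $d\ge3$ we show that the error is smaller than $n^{-2/(d+2)}$ by a further power of $n$. Least squares therefore converges strictly faster than the block estimators that were introduced as its tractable substitute. The proof adapts the coordinate change and the reflection tiling used by Elvey Price and Park for random antichains.

## 1 Introduction

We order $\mathbb R^d$ coordinatewise. Fix $d\ge2$ and a nondecreasing function $f:[0,1]^d\to\mathbb R$. We observe
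$$Y_k=f(X_k)+\xi_k,\qquad 1\le k\le n,$$
where the $X_k$ are uniform in $[0,1]^d$, the $\xi_k$ are standard normal, and all are independent. The *isotonic least squares estimator* $\hat f_n$ is a nondecreasing function minimizing $\sum_k(Y_k-\hat f_n(X_k))^2$. Its values at the design points $X_k$ are unique. Elsewhere we allow any measurable nondecreasing extension with values in $[\min_kY_k,\max_kY_k]$.

In dimension one, the error at a point with positive derivative has order $n^{-1/3}$. We study the corresponding question in higher dimensions. Throughout, $x^0\in(0,1)^d$ is a point for which there are $p\in(0,\infty)^d$ and $C_f<\infty$ with
$$|f(x)-f(x^0)-\langle p,x-x^0\rangle|\le C_f\|x-x^0\|^2\quad\text{for all $x$ near $x^0$}.\tag{1.1}$$
Our first result extends the cube-root bound to every dimension.

**Theorem 1.1.** *There is $C=C(d,f,x^0)$ such that, for all $n$ and $0<\delta\le1$,*
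$$\mathbb P\big(|\hat f_n(x^0)-f(x^0)|>\delta\big)\le\frac{C}{n\delta^{d+2}}.$$
*Moreover, $\mathbb E(\hat f_n(x^0)-f(x^0))^2\le Cn^{-2/(d+2)}$.*

This is the rate obtained by balancing bias and variance in a box with a corner at $x^0$. From dimension three onward, least squares does better.

**Theorem 1.2.** *If $d\ge3$, there is $C=C(d,f,x^0)$ such that*
$$\mathbb E\big(\hat f_n(x^0)-f(x^0)\big)^2\le Cn^{-\frac2{d+2}-\frac1{100d^3}}.$$
*In particular, $n^{1/(d+2)}(\hat f_n(x^0)-f(x^0))\to0$ in $L^2$.*

We have not optimized the extra exponent, and we do not determine the exact rate; see Conjecture 6.2.

### 1.1 Related results and applications

The one-dimensional limit theorem is due to Brunk [Br]. Consistency in several dimensions goes back to Hanson, Pledger and Wright [HPW]; see also [RWD]. Global risk bounds were proved by Chatterjee, Guntuboyina and Sen [CGS] for $d=2$ and by Han, Wang, Chatterjee and Samworth [HWCS] for all $d$. Han [Han] improved the logarithmic factors. These results give mean squared error $n^{-1/d}$ up to logarithms, which is optimal over all bounded nondecreasing functions. They give better rates for functions that are constant on few boxes or depend on few variables, but not for smooth strictly increasing functions.

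The *block estimators* of Fokianos, Leucht and Neumann [FLN] and Deng and Zhang [DZ] replace the upper and lower sets in the min-max formula for $\hat f_n$ by orthants. Han and Zhang [HZ] proved that the max-min block estimator has a nondegenerate limit law at scale $n^{-1/(d+2)}$ when the partial derivatives are positive. They also proved a matching local minimax lower bound. The local behavior of $\hat f_n$ itself was left open. To our knowledge, it was not known for $d\ge3$ whether $\hat f_n$ attains this rate, even for linear $f$.

Theorem 1.1 shows that it does, and Theorem 1.2 rules out a nondegenerate limit at that scale. There is no conflict with the minimax bound, whose competing functions do not satisfy (1.1) uniformly.

Our method comes from the work of Elvey Price and Park [EPP] on uniform random antichains. They transform each coordinate so that the relevant surface becomes a hyperplane, and split points into floor positions and heights. They then assemble global configurations from reflected simplices with common boundary values. We use all three steps, and Lemma 3.3 is a quantitative version of their matching lemma for expected maxima.

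Several other ingredients have precedents. Concentration of least squares estimators about their mean is studied in [KPR]. The volume-preserving diagonal symmetries of the coordinatewise order are standard for longest chains [CEH]. Maxima of empirical processes over upper sets were studied in [Du]. We view level sets as interfaces in a random field, following [IM, AW]; see [DEHP] for recent results on such interfaces.

### 1.2 Setting and proof strategy

A level set of $\hat f_n$ is an upper set maximizing a sum of observations. For $d\ge3$, its boundary collects noise of order $n^{1-1/d}$. Treating this amount as an error term leads to the rate $n^{-1/d}$. We instead treat it as a surface energy, which hardly changes when the boundary is translated and decreases when the boundary is corrugated.

To make translations available, we use logarithmic coordinates where [EPP] use Gaussian ones. Fix a small $\rho\in(0,1]$ and put
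$$a_i=x_i^0-\frac{\rho}{p_i},\qquad \varepsilon=d\Big(n\prod_i\frac\rho{p_i}\Big)^{-1/d},\qquad s_i=\frac d\varepsilon\log\frac{x_i-a_i}{x_i^0-a_i}\quad(x_i>a_i).\tag{1.2}$$
Thus $\varepsilon\asymp n^{-1/d}$. The map $x\mapsto s$ preserves the order and sends $x^0$ to $0$.

Let $\mathbf 1=(1,\dots,1)$ and $E=\mathbf 1^\perp$. Write $s=u+h\mathbf 1=(u,h)$, with *floor position* $u\in E$ and *height* $h\in\mathbb R$. Normalize the measure $|\cdot|$ on $E$ so that $ds=du\,dh$. Then
$$n\,dx=e^{\varepsilon h}\,du\,dh,$$
which is invariant under floor translations. We will see that $f-f(x^0)$ is bounded below by a function of the height alone, namely
$$g(h)=\rho\min(\varepsilon h,1).$$

This leads to the following model. Choose a constant $B\ge2$ such that the corner $x=\mathbf 1$ has height at most $B/\varepsilon$. Let $\mathbb T=E/M(E\cap\mathbb Z^d)$. Here $M$ is a power of two, so large that every bounded set used below projects injectively to $\mathbb T\times\mathbb R$. No constant will depend on $M$.

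The *cylinder* is $\mathbb T\times[-1/\varepsilon,B/\varepsilon]$, with $s\le s'$ if this holds for some lifts to $\mathbb R^d$. Let $\Pi$ be a Poisson process on the cylinder with intensity $e^{\varepsilon h}du\,dh$ and independent standard normal marks $\xi_s$. Let $U_t$ be the largest upper set of $\Pi$ maximizing
$$w_t(U)=\sum_{s=(u,h)\in U}\big(g(h)-t+\xi_s\big).$$
Its *interface* is the function
$$\phi_t(u)=\min\Big\{B/\varepsilon,\ \inf\{h:(u,h)\ge s\text{ for some }s\in U_t\}\Big\}.$$
Almost surely, $U_t$ consists of the points of $\Pi$ on or above the graph of $\phi_t$. The law of $\phi_t$ is invariant under translations of $\mathbb T$. Both theorems follow from the next estimate.

**Proposition 1.3.** *There are positive constants $C_1,C,c$, depending only on $d,\rho,B$, such that the following hold for $\varepsilon\le c$.*

*(i) If $\varepsilon^{d/(d+2)}\le\delta\le c$, then*
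$$\mathbb P\big(\phi_{-C_1\delta}(0)>-\delta/\varepsilon\big)\le C\varepsilon^d\delta^{-d-2}.$$

*(ii) If $d\ge3$, $K=\varepsilon^{-1/(200d^2)}$ and $\delta=\varepsilon^{d/(d+2)}/K$, then the same probability is at most $CK^{-2(d+2)}$.*

Section 2 deduces the theorems from this proposition, and Section 3 develops the estimates on tiles. Section 4 locates the interface and bounds its fluctuations, proving (i). Section 5 shows that the interface is nearly flat, proving (ii). The letters $C,c$ denote positive constants that may change from line to line.

## 2 From the cylinder to the estimator

### 2.1 Level sets

We first record a standard description of isotonic regression.

**Lemma 2.1.** *Let $V$ be a finite poset, and let $\hat y$ be the Euclidean projection of $y\in\mathbb R^V$ onto the nondecreasing vectors. Then $\{\hat y\ge t\}$ is the largest upper set maximizing $\sum_{v\in U}(y_v-t)$. Truncating $\hat y$ to an interval $[\alpha,\beta]$ gives the projection of $y$ onto the nondecreasing vectors with values in $[\alpha,\beta]$.*

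*Proof.* Write $w_t$ for the sum. By additivity, a union of maximizers is a maximizer, so there is a largest one, $U_t$. For $t<t'$,
$$w_t(U_t\cup U_{t'})+w_{t'}(U_t\cap U_{t'})=w_t(U_t)+w_{t'}(U_{t'})+(t'-t)\,\#(U_{t'}\setminus U_t),$$
so $U_{t'}\subset U_t$. By continuity, $\bigcap_{r<t}U_r$ maximizes $w_t$, and hence equals $U_t$. Therefore $U_t=\{\tilde y\ge t\}$ for some nondecreasing $\tilde y$.

For nondecreasing $\theta$ with values in $[\alpha,\beta]$,
$$\tfrac12\|y-\theta\|^2=\tfrac12\|y-\alpha\|^2-\int_\alpha^\beta w_t(\{\theta\ge t\})\,dt.$$
The truncation of $\tilde y$ maximizes the integrand for every $t\in(\alpha,\beta]$. Taking a large interval gives $\tilde y=\hat y$. ∎

### 2.2 The comparison

Subtracting a constant, assume $f(x^0)=0$.

**Lemma 2.2.** *If $\rho$ is small enough, then $a\in(0,1)^d$, and $f(x)\ge g(h(x))$ whenever $x\in[0,1]^d$ and $x_i>a_i$ for all $i$.*

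*Proof.* Put $r_i=p_i(x_i-x_i^0)/\rho>-1$, so that $\varepsilon h=\sum_i\log(1+r_i)$. If all $r_i\le d+1$, then (1.1) gives, for small $\rho$,
$$f(x)\ge\rho\sum_i(r_i-C\rho r_i^2)\ge\rho\sum_i\log(1+r_i).$$
The second step holds because $(r-\log(1+r))/r^2$ is bounded below by a positive constant on $(-1,d+1]$.

Otherwise, replace every $r_i$ by $\min(r_i,d+1)$, which does not increase $f$. The new values sum to at least $2$. The first inequality then gives $f(x)\ge\rho(2-C\rho d(d+1)^2)\ge\rho$. ∎

Fix such a $\rho$ from now on.

**Lemma 2.3.** *For $t\in\mathbb R$ and $1\le H\le1/\varepsilon$,*
$$\mathbb P(\hat f_n(x^0)<t)\le C\,\mathbb P(\phi_t(0)>-H)+Ce^{-cH^d}.$$

*Proof.* Let $W$ be the set of $x\in[0,1]^d$ with $x_i>a_i$ for all $i$ and height at least $-1/\varepsilon$. It is an upper set of the cube. In the coordinates (1.2) it is the simplex $\{s\le\bar s,\ h\ge-1/\varepsilon\}$, where $\bar s$ is the image of the corner $\mathbf 1$. Hence $W$ is also a lower set of the cylinder, and the two orders agree on $W$.

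Build a marked configuration on the cylinder from the pairs $(X_k,\xi_k)$ inside $W$ and an independent Poisson process outside $W$. The volume $v$ of $W$ in the cube is at most $1-\prod_ia_i$. For $0\le j\le n$, Stirling's formula gives
$$\frac{\mathbb P(\mathrm{Bin}(n,v)=j)}{\mathbb P(\mathrm{Poi}(nv)=j)}=\frac{\mathbb P(\mathrm{Poi}(n-nv)=n-j)}{\mathbb P(\mathrm{Poi}(n)=n)}\le C.$$
Thus the law of this configuration has density at most $C$ with respect to the law of $\Pi$.

We claim that $\hat f_n\ge t$ on $W\cap U_t$. Let $S$ be the set of points of $W\cap U_t$ at which $\hat f_n<t$. Since $W$ is a lower set of the cylinder, $U_t\setminus S$ is an upper set. Optimality of $U_t$ gives
$$\sum_S(g+\xi-t)\ge0.$$
On the other hand, adding $S$ to the design points where $\hat f_n\ge t$ gives an upper set of the design, because $W$ is an upper set of the cube. If $S$ were nonempty, Lemma 2.1 would give $\sum_S(f+\xi-t)<0$. This contradicts Lemma 2.2 and proves the claim.

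If $\phi_t(0)\le-H$, every point of the configuration in $[-H,0]^d\subset W$ belongs to $U_t$. When there is such a point, monotonicity gives $\hat f_n(x^0)\ge t$. Under the Poisson law, this cube is empty with probability at most $e^{-cH^d}$. ∎

*Proof of Theorems 1.1 and 1.2.* Apply Lemma 2.3 with $t=-C_1\delta$ and $H=\delta/\varepsilon$. In both cases of Proposition 1.3, $H$ is at least a positive power of $1/\varepsilon$, so the exponential term is negligible. Replacing $f(x)$ by $-f(\mathbf 1-x)$ gives the corresponding bounds for the upper tail.

Write $Z=|\hat f_n(x^0)-f(x^0)|$ and $\delta_0=n^{-1/(d+2)}$. Part (i) gives
$$\mathbb P(Z>y\delta_0)\le Cy^{-d-2}\qquad(0<y\le1/\delta_0),$$
after increasing $C$ to cover small $n$ and the two ends of the range. This is the first assertion of Theorem 1.1. Integration gives $\mathbb E\min(Z,1)^2\le C\delta_0^2$.

For $d\ge3$, part (ii) gives $\mathbb P(Z>C\delta_0/K)\le CK^{-2(d+2)}$. Hence
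$$\mathbb E\min(Z,1)^2\le C\delta_0^2K^{-2}+C\delta_0^2\int_0^\infty y\min\big(K^{-2(d+2)},y^{-d-2}\big)\,dy\le C\delta_0^2K^{-2},$$
and $K^{-2}\asymp n^{-1/(100d^3)}$.

Finally, $Z\le2\|f\|_\infty+\max_k|\xi_k|$ and $\mathbb P(Z>1)\le C/n$. Hölder's inequality gives $\mathbb E[Z^2;Z>1]\le Cn^{-3/4}\log(2n)$, which is negligible in both theorems. ∎

## 3 Estimates on tiles

### 3.1 Height functions and noise maxima

For $u\in E$, put $\mathcal L(u)=-\min_iu_i$. This function is subadditive, positively homogeneous and invariant under coordinate permutations. It satisfies $\|u\|/(2d)\le\mathcal L(u)\le\|u\|$.

Call a function $\phi$ on a subset of $E$ *admissible* if
$$\phi(u)-\phi(v)\le\mathcal L(u-v)\quad\text{for all }u,v.$$
Admissible functions are $1$-Lipschitz. A function on $E$ is admissible exactly when its epigraph is an upper set of $\mathbb R^d$. In particular, $\phi_t$ is admissible.

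If a bounded function satisfies this condition with $\alpha\mathcal L$ in place of $\mathcal L$, where $\alpha>0$, then
$$u\mapsto\inf_v\big(\phi(v)+\alpha\mathcal L(u-v)\big)\tag{3.1}$$
extends it to $E$ with the same condition. Truncation to an interval also preserves the condition.

Consider a Poisson process with finite diffuse intensity $\mu$ and independent standard normal marks. Write $\xi(S)$ for the sum of the marks in $S$, and put
$$\xi(Q,\phi)=\xi\big(\{(u,h)\in Q:h\ge\phi(u)\}\big).$$
A *noise maximum* is a variable $F=\sup_{S\in\mathcal S}\xi(S)$, where $\mathcal S$ is a deterministic family. Only finitely many sets of points compete, and all maximizers below can be chosen measurably.

**Lemma 3.1.** *(a) If $\mu\le\mu'$, then $\mathbb E_\mu F\le\mathbb E_{\mu'}F$. If $0<q\le1$, then $\mathbb E_{q\mu}F\ge q\,\mathbb E_\mu F$.*

*(b) If each of the noise maxima $F_1,\dots,F_k$ depends on a region of intensity mass at most $V$, where $V\ge1$, then*
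$$\mathbb E\max_j(F_j-\mathbb EF_j)_+\le C\big(\sqrt{V\log2k}+\log2k\big).$$

*Proof.* For (a), choose an optimal set for intensity $\mu$. Adding independent points does not change its expected sum. Retaining each point with probability $q$ multiplies its expected sum by $q$.

For (b), split the region of $F_j$ into at most $2V$ cells of mass at most one, and reveal them in turn. The martingale difference of a cell is bounded by $W+\mathbb EW$, where $W$ is the sum of the absolute marks in that cell. Since $\mathbb Ee^{2W}\le C$, we get $\log\mathbb Ee^{r(F_j-\mathbb EF_j)}\le Cr^2V$ for $0<r\le1$. The expected maximum is therefore at most $(\log2k+Cr^2V)/r$. Optimizing over $r$ finishes the proof. ∎

### 3.2 One-tile estimates

As in [EPP, Section 3.2], let
$$\Delta=\{u\in E:u_1\ge\dots\ge u_d\ge u_1-1\}.$$
We use the following facts from [Hu, Chapter 4]. The hyperplanes $u_i-u_j\in\mathbb Z$ cut $E$ into the images of $\Delta$ under the group generated by its side reflections. Every orbit of this group meets $\Delta$ exactly once. The group consists of coordinate permutations composed with translations by $E\cap\mathbb Z^d$, so it preserves admissibility.

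We use this tiling at scales $\ell$ that are powers of two. A tile of scale $2\ell$ is a union of $2^{d-1}$ tiles of scale $\ell$.

Put $b=2d$. A *window* over a tile $\Delta'$ of scale $\ell$ is a set $\Delta'\times[(i-b)\ell,(i+b)\ell]$ with $i\in\mathbb Z$. The graph of any admissible function on $\Delta'$ lies in some window. For Lebesgue intensity, define
$$P_\ell=\ell\Delta\times[-b\ell,b\ell],\qquad N_\ell=\mathbb E\sup_\phi\xi(P_\ell,\phi),\qquad\kappa_\ell=\frac{N_\ell}{|\ell\Delta|},$$
where $\phi$ ranges over the admissible functions on $\ell\Delta$ with $|\phi|\le b\ell$.

Suppose that the intensity on a bounded region $Q$ is at most $\nu$ times Lebesgue measure, where $\nu\ge1$. Let $Z$ be the maximum of $\xi(Q\cap(\Delta'\times\mathbb R),\phi)$ over admissible graphs in a given window over $\Delta'$. Points above the window are always counted and contribute mean zero. Points below it are never counted. Hence Lemma 3.1(a) gives
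$$\mathbb EZ\le\nu N_\ell,\qquad\text{and }\ \mathbb EZ=0\ \text{ if the window misses }Q.\tag{3.2}$$

**Lemma 3.2.** *If $d\ge3$, then $c\le\kappa_\ell\le C$. If $d=2$, then $\kappa_\ell\le C\log2\ell$.*

*Proof.* Split $2\ell\Delta$ into tiles of scale $\ell$. Over each one, an admissible graph in $P_{2\ell}$ lies in one of boundedly many windows. By (3.2) and Lemma 3.1(b),
$$N_{2\ell}\le2^{d-1}N_\ell+C\ell^{d/2}.$$
Thus $\kappa_{2\ell}\le\kappa_\ell+C\ell^{1-d/2}$, and summation gives the upper bounds.

For the lower bound, split $\ell\Delta$ into tiles $\Delta'$ of scale one. On each, choose the better of the functions $0$ and $-\operatorname{dist}(u,\partial\Delta')/(2d)$. The resulting function is admissible, and every tile has the same positive expected gain. ∎

### 3.3 Matching boundary values

The next lemma shows that little is lost by prescribing suitable boundary values. The contractions in its proof follow [EPP, Section 5.1].

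**Lemma 3.3.** *Let $d\ge3$. For every scale $\ell$ there is a deterministic admissible function $\psi$ on $\ell\Delta$, with $|\psi|\le b\ell$, such that*
$$\mathbb E\sup\big\{\xi(P_\ell,\phi):\phi\text{ admissible},\ |\phi|\le b\ell,\ \phi=\psi\text{ on }\partial(\ell\Delta)\big\}\ge(\kappa_\ell-C\ell^{-1/6})\,|\ell\Delta|.$$

*Proof.* Set $\lambda=\frac12\ell^{-1/6}$. Contract floor positions toward the barycenter of $\ell\Delta$ by the factor $1-\lambda$, and multiply heights by $(1-\lambda)^2$. The contracted tile $\widetilde\Delta$ is at distance at least $c\lambda\ell$ from $\partial(\ell\Delta)$. The functions defining $N_\ell$ are mapped to a family $\mathcal F$ of functions on $\widetilde\Delta$ satisfying
$$\phi(u)-\phi(v)\le(1-\lambda)\mathcal L(u-v).\tag{3.3}$$
Put $\widetilde P=\widetilde\Delta\times[-b\ell,b\ell]$. The contraction has Jacobian $(1-\lambda)^{d+1}$, so Lemma 3.1(a) gives
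$$\mathbb E\sup_{\phi\in\mathcal F}\xi(\widetilde P,\phi)\ge(1-\lambda)^{d+1}N_\ell.$$

Let $\tau=c\lambda^2\ell$, with $c$ small. By the entropy bound for Lipschitz functions [KT], $\mathcal F$ is covered by $k$ uniform balls of radius $\tau$ centered in $\mathcal F$, where
$$\log 2k\le C(\ell/\tau)^{d-1}\le C\ell^{(d-1)/3}.$$
By Lemma 3.1(b), there is one ball such that restricting to it lowers the expected supremum by at most
$$C\ell^{d/2+(d-1)/6}\le C\ell^{d-1-1/6}.$$
Extend the center of this ball to a function $\psi$ on $\ell\Delta$ satisfying (3.3) and $|\psi|\le b\ell$.

For $\phi\in\mathcal F$ in that ball, $u\in\widetilde\Delta$, $v\in\partial(\ell\Delta)$ and either sign,
$$\pm(\phi(u)-\psi(v))\le\tau+(1-\lambda)\mathcal L(\pm(u-v))\le\mathcal L(\pm(u-v)).$$
So $\phi$ on $\widetilde\Delta$ and $\psi$ on $\partial(\ell\Delta)$ together form an admissible function. By (3.1) and truncation, it extends to $\ell\Delta$ with absolute value at most $b\ell$.

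Choose the optimal $\phi$ using only the points in $\widetilde P$. The remaining points of $P_\ell$ are independent of its extension and contribute mean zero. Since $\kappa_\ell\le C$, the total loss is $O(\ell^{-1/6})$ per unit area. ∎

## 4 The first bound of Proposition 1.3

In this section and the next, $\varepsilon$ is small and $\Lambda=\log(1/\varepsilon)$. All levels satisfy $|t|\le\rho/4$, and all constants are uniform in $t$. Put
$$h_t=\frac{t}{\rho\varepsilon},\qquad A_t=\{(u,h)\in\Pi:h\ge h_t\}.$$
Thus $A_t$ is the set that would be chosen without noise. For every upper set $U$,
$$w_t(U)-w_t(A_t)=\xi(U)-\xi(A_t)-\sum_{U\triangle A_t}|g-t|.\tag{4.1}$$
The intensity on the cylinder lies between two positive constants, and $|g(h)-t|\ge c\varepsilon|h-h_t|$ there.

### 4.1 The position of the interface

We begin with a rough bound.

**Lemma 4.1.** *We have $\mathbb E\max_U\xi(U)\le C\Lambda|\mathbb T|$, where $U$ ranges over the upper sets of $\Pi$. Moreover, for $z>0$,*
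$$\mathbb P(|\phi_t(0)-h_t|>z)\le\frac{C\Lambda}{\varepsilon z^2}.$$

*Proof.* Tile $\mathbb T$ at the smallest scale $\ell\ge B/\varepsilon$. Over each tile, a single window contains the full height range of the cylinder. The first claim follows from (3.2) and Lemma 3.2.

Since (4.1) is nonnegative for $U=U_t$, we obtain
$$\mathbb E\sum_{U_t\triangle A_t}|h-h_t|\le C\Lambda|\mathbb T|/\varepsilon.$$
We may assume $z\ge1$ and $h_t+z<B/\varepsilon$. Let $Q=[h_t+z/2,h_t+z]^d$. By translation invariance, the part of the last sum lying in $Q$ has mean at most $Cz^{d-1}\Lambda/\varepsilon$.

If $\phi_t(0)>h_t+z$, all points in $Q$ belong to $A_t\setminus U_t$. There are at least $cz^d$ points in $Q$, except with probability $Cz^{-d}$, and then this part of the sum is at least $cz^{d+1}$. Markov's inequality bounds the upper tail. For the lower tail, use $[h_t-z,h_t-z/2]^d$ in the same way. ∎

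The next lemma shows that the interface cannot sit far above $h_t$ unless it also has a heavy lower tail. Its proof uses the fact that a vertical translation multiplies the intensity by a constant.

**Lemma 4.2.** *For $h_t\le m\le1/\varepsilon$,*
$$m-h_t\le C\Lambda^2+C\int_0^\infty\mathbb P(\phi_t(0)\le m-z)^{3/4}\,dz.$$

*Proof.* Let $\Psi=\mathbb E[w_t(U_t)-w_t(A_t)]$. By (4.1) and Lemma 4.1, $0\le\Psi\le C\Lambda|\mathbb T|$.

Retain each point of $\Pi$ with probability $q=e^{-\varepsilon}$ and lower its height by one. Discard the points that leave the cylinder, and fill the top layer of thickness one with independent marked points of intensity $e^{\varepsilon h}$. The new process $\Pi'$ has the same law as $\Pi$.

Let $U'$ and $A'$ consist of the surviving images of $U_t$ and $A_t$, respectively, together with all the new points. Then $U'$ is an upper set of $\Pi'$. The set $A'$ consists of the points of height at least $h_t-1$, so its expected weight differs from that of $A_t$ by at most $C\varepsilon|\mathbb T|$. Hence
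$$\Psi\ge\mathbb E[w_t(U')-w_t(A')]-C\varepsilon|\mathbb T|.$$

For $s\in\Pi$, let $\chi_s=1_{U_t}(s)-1_{A_t}(s)$. The expectation on the right equals
$$q\,\mathbb E\sum_{h\ge1-1/\varepsilon}\chi_s\big(g(h-1)-t+\xi_s\big).$$
In the omitted bottom layer, $\chi_s\ge0$ and $g(h-1)-t<0$. Consequently,
$$-\mathbb E\sum_{s\in\Pi}\chi_s\big(g(h)-g(h-1)\big)\le(q^{-1}-1)\Psi+C\varepsilon|\mathbb T|+\mathbb E\sum_{s\in U_t,\ h<1-1/\varepsilon}|\xi_s|.\tag{4.2}$$

To bound the last term, let $W$ be the sum of the absolute marks in the bottom layer over $\Delta$. If one of these points lies in $U_t$, then $\phi_t(0)<h_t-1/(2\varepsilon)$. This event $\mathcal E$ has probability at most $C\Lambda\varepsilon$ by Lemma 4.1. Therefore
$$\mathbb E[W;\mathcal E]\le\Lambda\,\mathbb P(\mathcal E)+e^{-\Lambda}\,\mathbb E[We^W]\le C\Lambda^2\varepsilon.$$
By translation invariance, the right side of (4.2) is at most $C\Lambda^2\varepsilon|\mathbb T|$.

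The difference $g(h)-g(h-1)$ is nonnegative, and equals $\rho\varepsilon$ for $h\le1/\varepsilon$. Terms of height above $m$ contribute nonnegatively to the left side of (4.2), so we may drop them. This gives
$$c(m-h_t)|\mathbb T|\le\mathbb E\#\{s\in A_t:h\le m\}\le\mathbb E\#\{s\in U_t:h\le m\}+C\Lambda^2|\mathbb T|.$$

A point of $U_t$ in $\Delta\times[m-j-1,m-j]$ forces $\phi_t(0)\le m-j+d$. The number of points of $\Pi$ in this cell has bounded fourth moment. By Hölder's inequality, the expected number belonging to $U_t$ is at most $C\,\mathbb P(\phi_t(0)\le m-j+d)^{3/4}$. Summing over $j\ge0$ and using translation invariance proves the lemma. ∎

### 4.2 Fluctuations

We use two standard facts about a Poisson process $\Pi$ with intensity $\mu$ on a general space [LP, Theorems 4.1 and 18.7]. Write $\Pi+z$ for the process with the point $z$ added. For nonnegative $F$ and square-integrable $S$, the Mecke formula and the Poincaré inequality state that
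$$\mathbb E\sum_{z\in\Pi}F(z,\Pi)=\int\mathbb EF(z,\Pi+z)\,\mu(dz),\qquad\operatorname{Var}S\le\int\mathbb E\big(S(\Pi+z)-S(\Pi)\big)^2\mu(dz).$$
We apply them to the marked process.

**Lemma 4.3.** *Let $t<t+\delta$ be two levels, and let $Q$ be a subset of the cylinder with intensity mass $V>0$. Then*
$$\mathbb P(Q\cap U_t=\varnothing)\,\mathbb P(Q\cap\Pi\subset U_{t+\delta})\le\frac C{\delta^2V}.$$

*Proof.* Let $\theta$ be the projection of $(g-t+\xi_s)_{s\in\Pi}$ onto the nondecreasing vectors with values in $[0,\delta]$. Put $S=\sum_{s\in Q\cap\Pi}\theta_s$. We first show that $\operatorname{Var}S\le CV$.

Add a point at position $z$ with mark $r$, and let $G_z(r)$ be the resulting value of $S$. The vector $\theta$ has a nondecreasing extension to $z$, with some value $\theta_z\in[0,\delta]$. For the mark $r_0=\theta_z-g(z)+t$, this extension has zero residual at $z$, so it is the new projection. Thus
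$$|r_0|\le2,\qquad|G_z(r_0)-S|\le\delta1_Q(z).$$

Let $\xi$ be standard normal with density $\varphi$. For every $r$,
$$\mathbb E\big[|\xi-r_0|;\ r\text{ lies between }r_0\text{ and }\xi\big]\le C\varphi(r).$$
Writing $G_z(\xi)-G_z(r_0)$ as an integral and applying Cauchy–Schwarz gives
$$\mathbb E_\xi(G_z(\xi)-S)^2\le C1_Q(z)+C\,\mathbb E_\xi G_z'(\xi)^2.$$
The Poincaré inequality and the Mecke formula now yield
$$\operatorname{Var}S\le CV+C\,\mathbb E\sum_{s\in\Pi}\Big(\frac{\partial S}{\partial\xi_s}\Big)^2.$$
Projection onto a convex set is $1$-Lipschitz, so the last sum is at most $\#(Q\cap\Pi)$. Hence $\operatorname{Var}S\le CV$.

By Lemma 2.1, $S=0$ on the first event in the statement, and $S=\delta\,\#(Q\cap\Pi)$ on the second. Also, $\#(Q\cap\Pi)<V/2$ has probability at most $4/V$. Comparing two independent copies of $S$ bounds the product of the probabilities by $4\operatorname{Var}S/(\delta V)^2+4/V$. ∎

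Taking $Q=[m-z,m]^d$ gives, for all $m$ and $z>0$,
$$\mathbb P(\phi_t(0)\ge m)\,\mathbb P(\phi_{t+\delta}(0)\le m-z)\le C\delta^{-2}z^{-d}.\tag{4.3}$$
If this cube leaves the cylinder, one of the two probabilities is zero.

*Proof of Proposition 1.3(i).* Put $H=\delta/\varepsilon$, and let $m_t$ be a median of $\phi_t(0)$. Lemma 4.1 gives $m_t\le1/\varepsilon$. By (4.3),
$$\mathbb P(\phi_{t+\delta}(0)\le m_t-z)+\mathbb P(\phi_{t-\delta}(0)\ge m_t+z)\le C\delta^{-2}z^{-d}.\tag{4.4}$$
Since $3d/4>1$ and $\delta^{-2/d}\le H$, it follows that
$$\int_0^\infty\mathbb P(\phi_{t+\delta}(0)\le m_t-z)^{3/4}\,dz\le CH.\tag{4.5}$$

We also have $\Lambda^2\le H$. Lemma 4.2 at level $t+\delta$ therefore gives $m_t\le h_{t+\delta}+C_2H$, with $C_2$ independent of $t$. This inequality is trivial when $m_t<h_{t+\delta}$.

Choose a constant $C_1$ so large that, for $t=-(C_1-1)\delta$,
$$h_{t+\delta}=-(C_1-2)H/\rho\le-(C_2+2)H.$$
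The three levels used are in the permitted range when $\delta\le c$. Now $m_t\le-2H$, so (4.4) gives
$$\mathbb P(\phi_{-C_1\delta}(0)>-H)\le\mathbb P(\phi_{t-\delta}(0)\ge m_t+H)\le C\delta^{-2}H^{-d}=C\varepsilon^d\delta^{-d-2}.\qquad∎$$

## 5 The second bound of Proposition 1.3

Let $d\ge3$ and $|t|\le\varepsilon^{1/2}$. We show that the interface is nearly flat, which allows a wide thin box in Lemma 4.3. Set
$$L=\varepsilon^{-1/d},\qquad e_t=\frac{\mathbb E\,\xi(U_t)}{|\mathbb T|},$$
and let $\ell$ be the power of two in $[L^{3/4},2L^{3/4})$. We bound $e_t$ from both sides in terms of the same constant $\kappa_\ell$.

### 5.1 The lower bound for the noise

**Lemma 5.1.** *We have $e_t\ge\kappa_\ell-CL^{-1/8}$.*

*Proof.* Tile $\mathbb T$ at scale $\ell$, and transport the boundary values $h_t+\psi$ from Lemma 3.3 to every tile by reflections. They agree where tiles meet, because each orbit meets $\ell\Delta$ once.

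In each tile, choose an optimal admissible function with these boundary values that stays within $b\ell$ of $h_t$. The pieces form an admissible function on $E$. To see this, split a segment at the tile boundaries and add the inequalities, using the homogeneity of $\mathcal L$. Let $U$ be the set of points on or above its graph.

The intensity in the height range used is at least $1-C\varepsilon^{1/2}$. Lemmas 3.1(a) and 3.3 give
$$\mathbb E\,\xi(U)\ge(\kappa_\ell-C\ell^{-1/6}-C\varepsilon^{1/2})|\mathbb T|.$$
Also, $\mathbb E\sum_{U\triangle A_t}|g-t|\le C\varepsilon\ell^2|\mathbb T|$. By (4.1) and the optimality of $U_t$,
$$e_t\ge\kappa_\ell-C(\ell^{-1/6}+\varepsilon^{1/2}+\varepsilon\ell^2).$$
Each error term is $O(L^{-1/8})$. ∎

### 5.2 The cost of a slope

Let $D\subset E$ be a Euclidean cube of side $L$ centered at $0$. The mean slope of the interface over $D$ is
$$\sigma=\frac1{|D|}\int_D\nabla\phi_t\,du.$$

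**Lemma 5.2.** *We have $e_t\le\kappa_\ell-cL^{-1/16}\,\mathbb E\|\sigma\|+CL^{-1/8}$.*

*Proof.* We first reduce to a box. Put
$$Q_k=D\times[(k-d)L,(k+d)L],\qquad k^*=\lfloor\phi_t(0)/L\rfloor.$$
The graph of $\phi_t$ over $D$ lies in $Q_{k^*}$. We have $|k^*|\le C/\varepsilon$, and Lemma 4.1 gives
$$\mathbb E(|k^*|+1)\le C\sqrt{\Lambda/\varepsilon}\,/L=C\sqrt\Lambda\,L^{d/2-1}.\tag{5.1}$$
Define
$$Z_k=\xi\big(D\times((k+d)L,\infty)\big)-\xi\big(D\times(0,\infty)\big).$$
The subtracted term has mean zero, so translation invariance gives
$$|D|\,e_t=\mathbb E\,\xi(Q_{k^*},\phi_t)+\mathbb EZ_{k^*}.\tag{5.2}$$

The sequence $(Z_k)$ is a two-sided walk with $Z_{-d}=0$. Its increments are independent and centered, with variance at most $CL^d$. Doob's inequality on dyadic ranges of $k$ gives
$$\mathbb E\max_{|k|\le C/\varepsilon}\frac{Z_k^2}{|k|+1}\le C\Lambda L^d.$$
By Cauchy–Schwarz and (5.1),
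$$\mathbb E|Z_{k^*}|\le C\Lambda L^{3d/4-1/2}\le C\Lambda L^{-1/4}|D|.\tag{5.3}$$

Next we cover the box by slanted columns. Put $\eta=L^{-1/16}$. Let $\beta$ be one of the vectors $\pm\eta v$, where $v$ runs through a fixed orthonormal basis of $E$. Define
$$\vartheta=\prod_i(1+\beta_i)^{1/d},\qquad T_\beta(s)=\Big(\frac{\vartheta s_i}{1+\beta_i}\Big)_{i\le d}.$$
Since $\sum_i\beta_i=0$, we have $\vartheta\ge1-C\eta^2$. The map $T_\beta$ preserves volume and order, and sends $\mathbf 1+\beta$ to $\vartheta\mathbf 1$. In particular, it maps admissible graphs to admissible graphs.

For a floor region $D'$, the image under $T_\beta$ of the graph of $\phi_t$ over $D'$ has a floor projection of area
$$\vartheta^{-1}\int_{D'}\big(1-\langle\beta,\nabla\phi_t\rangle\big)\,du.\tag{5.4}$$
Indeed, the integral is the volume swept out by translating the graph along $\mathbf 1+\beta$. After applying $T_\beta$, this becomes a vertical translation through height $\vartheta$.

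A *slanted column* is a set $T_\beta^{-1}(\Delta'\times\mathbb R)$, where $\Delta'$ is a tile of scale $\ell$. Its windows are the preimages of the windows over $\Delta'$. At most $C(L/\ell)^{d-1}$ slanted columns meet $Q_k$, each in volume at most $C\ell^{d-1}L$.

For each such column, and each of its windows within distance $CL$ of $Q_k$, define a noise maximum $F$. It is the largest sum of the marks that lie in both $Q_k$ and the column, on or above an admissible graph that crosses the column inside that window. By (3.2), applied after $T_\beta$,
$$\mathbb EF\le\nu_kN_\ell,\qquad\text{where }\nu_k=1+C\varepsilon L(|k|+1).$$
Moreover, $\mathbb EF=0$ if the window misses $Q_k$.

Let $\mathcal R$ be the largest value of $(F-\mathbb EF)_+$ over all $|k|\le C/\varepsilon$, all $\beta$, and all these columns and windows. There are polynomially many choices in $1/\varepsilon$. Lemma 3.1(b) gives
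$$(L/\ell)^{d-1}\,\mathbb E\mathcal R\le C(L/\ell)^{d-1}\sqrt{\Lambda\ell^{d-1}L}\le C\sqrt\Lambda\,L^{-1/4}|D|.\tag{5.5}$$

In each slanted column meeting $Q_{k^*}$, select a window containing the part of the graph of $\phi_t$ in that column. It lies within distance $CL$ of $Q_{k^*}$, because the transformed graph is Lipschitz and the original graph meets $Q_{k^*}$.

Let $J_\beta$ be the number of selected windows that meet $Q_{k^*}$. These windows lie over the $C\ell$-neighborhood of $D$. Applying (5.4) to that neighborhood gives
$$J_\beta\,|\ell\Delta|\le|D|\big(1-\langle\beta,\sigma\rangle+C\eta^2+C\ell/L\big).$$
Summing over columns, we obtain, simultaneously for all $\beta$,
$$\xi(Q_{k^*},\phi_t)\le\nu_{k^*}\kappa_\ell|D|\big(1-\langle\beta,\sigma\rangle+C\eta^2+C\ell/L\big)+C(L/\ell)^{d-1}\mathcal R.$$

For one choice of $\beta$, we have $\langle\beta,\sigma\rangle\ge c\eta\|\sigma\|$. Now take expectations. We have $\|\sigma\|\le1$ and $c\le\kappa_\ell\le C$, while (5.1) gives $\mathbb E(\nu_{k^*}-1)\le C\sqrt{\Lambda\varepsilon}$. Combining this with (5.2), (5.3) and (5.5) yields
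$$e_t\le\kappa_\ell-c\eta\,\mathbb E\|\sigma\|+C\big(\eta^2+\Lambda L^{-1/4}+\sqrt{\Lambda\varepsilon}\big).$$
The last term is $O(L^{-1/8})$. ∎

**Corollary 5.3.** *For every $u\in E$,*
$$\mathbb E|\phi_t(u)-\phi_t(0)|\le C\big(L+L^{-1/16}\|u\|\big).$$

*Proof.* Lemmas 5.1 and 5.2 give $\mathbb E\|\sigma\|\le CL^{-1/16}$. The average of $\phi_t$ over $u+D$ differs from $\phi_t(u)$ by at most $CL$. At every $u$, the gradient of this average has the law of $\sigma$. Integrate that gradient along the segment from $0$ to $u$. ∎

### 5.3 Improved fluctuations

*Proof of Proposition 1.3(ii).* In this case,
$$K=L^{1/(200d)},\qquad H=\delta/\varepsilon=L^{2d/(d+2)}/K,\qquad\delta^2H^d=K^{-(d+2)}.$$
Since $\delta\le\varepsilon^{3/5}$, Corollary 5.3 applies to all levels that are bounded multiples of $\delta$. Put $R=K^8H$.

Cover the floor ball of radius $R$ by a net of mesh $H/12$ with at most $CK^{8(d-1)}$ points. Use the Lipschitz bound between net points, and Markov's inequality at each of them. As $L/H\le KL^{-1/5}$, we obtain
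$$\mathbb P\Big(\sup_{\|u\|\le R}|\phi_t(u)-\phi_t(0)|\ge\frac H3\Big)\le CK^{8(d-1)}\,\frac{L+L^{-1/16}R}{H}\le CK^{8d}L^{-1/16}\le CK^{-2(d+2)}.$$
Call the last bound $q$. For small $\varepsilon$, we have $q\le1/4$.

For $|m|\le1/(2\varepsilon)$, consider the box
$$Q=\{\|u\|\le R\}\times[m-2H/3,\ m-H/3].$$
Its intensity mass $V$ satisfies
$$\delta^2V\ge cK^{8(d-1)-(d+2)}\ge cK^{2(d+2)}.$$
If $\phi_t(0)\ge m$, then $Q$ misses $U_t$, except on an event of probability at most $q$. If $\phi_{t+\delta}(0)\le m-H$, then all points in $Q$ belong to $U_{t+\delta}$, except on another such event. Lemma 4.3 gives
$$\big(\mathbb P(\phi_t(0)\ge m)-q\big)_+\big(\mathbb P(\phi_{t+\delta}(0)\le m-H)-q\big)_+\le CK^{-2(d+2)}.$$

By Lemma 4.1, both $m_t$ and $m_t+H$ lie in the allowed range for $m$. Apply this inequality at levels $(t,t+\delta)$ with $m=m_t$, and at levels $(t-\delta,t)$ with $m=m_t+H$. We get
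$$\mathbb P(\phi_{t+\delta}(0)\le m_t-H)+\mathbb P(\phi_{t-\delta}(0)\ge m_t+H)\le CK^{-2(d+2)}.\tag{5.6}$$

The bound (4.4) still holds, since its proof did not use a lower bound on $\delta$. For $y\ge1$, combining it with (5.6) gives
$$\mathbb P(\phi_{t+\delta}(0)\le m_t-yH)\le C\min\big(K^{-2(d+2)},\,K^{d+2}y^{-d}\big)\le Cy^{-2d/3}.$$
The last step uses $\min(\alpha,\beta)\le\alpha^{1/3}\beta^{2/3}$. Since $y^{-d/2}$ is integrable at infinity for $d\ge3$, the estimate (4.5) holds with the present $H$.

Lemma 4.2 now gives $m_t\le h_{t+\delta}+C_2H$ as before, after increasing $C_2$. Choose $C_1$ for this value of $C_2$ in both parts of the proposition. At $t=-(C_1-1)\delta$ we have $m_t\le-2H$, and (5.6) gives
$$\mathbb P(\phi_{-C_1\delta}(0)>-H)\le CK^{-2(d+2)}.\qquad∎$$

## 6 Applications and open questions

### 6.1 Integrated risk and other designs

**Corollary 6.1.** *Suppose that the nondecreasing function $f$ is $C^2$, with positive partial derivatives, near a compact set $S\subset(0,1)^d$. Then*
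$$\mathbb E\int_S(\hat f_n-f)^2\,dx\le\begin{cases}Cn^{-1/2},&d=2,\\[2pt] Cn^{-\frac2{d+2}-\frac1{100d^3}},&d\ge3.\end{cases}$$

*Proof.* The constants $\rho$ and $B$, and the constants in Section 2, can be chosen uniformly for $x^0\in S$. Integrate Theorems 1.1 and 1.2. ∎

Any fixed positive noise variance is covered by rescaling $f$. The theorems also hold for designs with independent coordinates and positive $C^1$ marginal densities. Applying the marginal distribution functions makes such a design uniform, and preserves both the order and (1.1).

### 6.2 Open questions

The following heuristic, in the manner of [IM], suggests the exact rate. Moving the interface by $H$ over a region of width $R$ costs about $H^2R^{d-3}$ in surface energy and $\varepsilon H^2R^{d-1}$ in signal. It can gain about $(HR^{d-1})^{1/2}$ in noise. Balancing the three terms gives $R=\varepsilon^{-1/2}$ and $H=\varepsilon^{-(5-d)/6}$, as long as this is at least the spacing between points. The estimation error is $\varepsilon H$.

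**Conjecture 6.2.** *For smooth $f$ with positive partial derivatives, the typical size of $\hat f_n(x^0)-f(x^0)$ is $n^{-(d+1)/(6d)+o(1)}$ when $2\le d\le5$, and $n^{-1/d+o(1)}$ when $d\ge5$.*

Our comparison relies on an exact symmetry of the design, which is absent for a lattice or a general density.

**Question 6.3.** Do Theorems 1.1 and 1.2 hold for these designs?

## AI disclosure statement

This paper was written by an AI system. Its proofs have not been refereed or formally verified, and its account of earlier work may omit recent results.
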